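\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\mono}{\mathbf{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\nor}{\mathrm{nor}}

\title{Motivated Classes and Monodromy at Infinity}
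\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hodge conjecture predicts that every Hodge class is motivated in the sense of Andr\'e. Motivated classes are absolute Hodge, and they are algebraic if the Lefschetz standard conjecture holds. We prove that a Hodge class on a Calabi--Yau fourfold is motivated whenever its Hodge locus reaches infinite distance in moduli, and we prove the same for Hodge classes on all powers of a Calabi--Yau threefold. For hypersurfaces in $\PP^5$ of any degree, we prove that a non-rigid Hodge class is motivated if the boundary of its Hodge locus is log canonical in codimension one. None of these results makes an assumption on the size of the monodromy group. We then apply the method to the family of sextic fourfolds studied by Voisin and Urbanik.
\end{abstract}

\tableofcontents

\section{Introduction}

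Let $f : X \to S$ be a smooth projective morphism of complex varieties with connected fibres, with $S$ smooth and quasi-projective. For a rational cohomology class $v$ on a fibre $X_s$ there are implications
\[ \text{algebraic} \implies \text{motivated} \implies \text{absolute Hodge} \implies \text{Hodge}, \]
and the Hodge conjecture asserts that they can all be reversed. The \emph{motivated} classes of Andr\'e \cite{And} are those obtained from algebraic cycles when one is also allowed to invert the hard Lefschetz isomorphisms. A motivated class is absolute Hodge in the strong sense of Deligne \cite{Del82}: each of its conjugates is a single rational class, the same in the de Rham and in all $\ell$-adic realizations. Its Hodge locus is defined over $\overline{\Q}$ if $f$ is \cite[\S 1]{Voi}. It is algebraic if the Lefschetz standard conjecture holds.

Hodge classes on abelian varieties are motivated \cite{Del82,And}. The proof deforms the class to a smooth fibre on which it is understood, and in a general family no such fibre is available. Voisin \cite{Voi} and Urbanik \cite{Urb} use the monodromy of the Hodge locus instead. When this group is so large that it singles out the line spanned by $v$, they obtain weak forms of the absolute Hodge conjecture for $v$. In this paper we study $v$ at the \emph{boundary} of its Hodge locus. There the fibre breaks into pieces, and in many cases birational geometry forces the pieces to satisfy the Hodge conjecture.

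\begin{notn}
Cohomology has rational coefficients, and we usually omit Tate twists. For an irreducible closed subvariety $Z \subset S$ with normalization $Z^{\nor}$, we write $\mono_Z$ for the identity component of the Zariski closure of the monodromy of $\bigoplus_k R^k f_*\Q$ on $Z^{\nor}$. When $s \in Z$ we fix a lift of $s$ to $Z^{\nor}$, so that $\mono_Z$ acts on the cohomology of $X_s$ and of its powers.
\end{notn}

The case to keep in mind is that of a Hodge class $v$ and an irreducible component $Z$ of the locus along which $v$ stays Hodge. Then $Z$ is algebraic and $\mono_Z$ fixes $v$ \cite{CDK}.

\begin{defn}
Suppose the fibres of $f$ have dimension $n$ and trivial canonical bundle. A \emph{degeneration along $Z$} consists of a smooth curve $C$, a point $0 \in C$, and a morphism $C \setminus \{0\} \to Z^{\nor}$. Let $N$ be the logarithm of the unipotent part of its local monodromy on $H^n$. The degeneration is \emph{at infinite distance} if $N$ does not kill the line $F^n$ of the limit Hodge filtration. We say $Z$ is \emph{unbounded} if it admits such a degeneration.
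\end{defn}

By a theorem of Wang \cite{Wang}, the condition on $N$ says that $0$ is at infinite distance for the Weil--Petersson metric. Large complex structure limits and Tyurin degenerations are examples. Our main results are the following two theorems. By a \emph{Calabi--Yau threefold} we mean a smooth projective threefold with trivial canonical bundle and $h^{1,0} = h^{2,0} = 0$.

\begin{thm}\label{fourfolds}
Let $f$ be a family of fourfolds with trivial canonical bundle, and let $Z \subset S$ be an unbounded subvariety containing $s$. Then every Hodge class on $X_s$ which is fixed by $\mono_Z$ is motivated. In particular, a Hodge class whose Hodge locus is unbounded is motivated.
\end{thm}

\begin{thm}\label{threefolds}
Let $f$ be a family of Calabi--Yau threefolds, and let $Z \subset S$ be an unbounded subvariety containing $s$. Then every Hodge class on a power of $X_s$ which is fixed by $\mono_Z$ is motivated. If $s$ is Hodge generic in $Z$, then all Hodge classes on all powers of $X_s$ are motivated, and the motivic Galois group of $X_s$ equals its Mumford--Tate group.
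\end{thm}

The mechanism is easiest to see for fourfolds, where it rests on two facts. They are established in \S\ref{globalsec} and \S\ref{mmpsec}.

\begin{prop}\label{key}
Let $\cX \to C$ be a projective family over a smooth curve, which is smooth over $C \setminus \{0\}$ and semistable at $0$. Let $E_1, \dots, E_r$ be the components of the special fibre.
\begin{itemize}
\item[(i)] The invariants of $\pi_1(C \setminus \{0\})$ in $H^k(X_t)$ form an Andr\'e motive which is a direct summand of $\bigoplus_i H^k(E_i)$.
\item[(ii)] If the smooth fibres have trivial canonical bundle and the degeneration is at infinite distance, then every $E_i$ is uniruled.
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{fourfolds} (assuming \ref{key})]
Hodge classes of degree other than four are algebraic, so let $v \in H^4(X_s)$. By Lemma \ref{reduction} below and semistable reduction, we may assume that $v$ is an invariant class in a family as in Proposition \ref{key}(ii). By part (i), $v$ is the image of a Hodge class in $\bigoplus_i H^4(E_i)$ under a motivated correspondence. Each $E_i$ is a uniruled fourfold, so it satisfies the Hodge conjecture by Conte and Murre \cite{CM}. Hence $v$ is motivated.
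\end{proof}

Theorem \ref{threefolds} needs more, since high powers of a uniruled variety are not known to satisfy the Hodge conjecture. We show that the limit motive of a Calabi--Yau threefold at infinite distance is built from abelian motives, and that this property passes to products.

Our third theorem requires neither a trivial canonical bundle nor a point at infinite distance. Let $S$ be the space of smooth hypersurfaces of degree $d \geq 3$ in $\PP^5$, and let $q : S \to \overline{M}$ be the map to the projective GIT quotient. Let $M^{\mathrm{nlc}} \subset \overline{M}$ be the image of the semistable hypersurfaces $Y$ for which $(\PP^5, Y)$ is not log canonical. This is a closed subset. Nodes, simple singularities, ordinary points of multiplicity at most five and normal crossings are all log canonical.

\begin{thm}\label{hypersurfaces}
Let $Z \subset S$ be a subvariety containing $s$, and suppose the closure $\overline{Z}$ of $q(Z)$ has positive dimension. If $\overline{Z} \cap M^{\mathrm{nlc}}$ is empty or has codimension at least two in $\overline{Z}$, then every Hodge class on $X_s$ which is fixed by $\mono_Z$ is motivated.
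\end{thm}

The tool here is a weak Lefschetz theorem for divisors which are big but not necessarily ample (Lemma \ref{biglef}).

We give two applications. The first concerns the example of \cite[Example 3.4]{Voi}, for which the Hodge conjecture is open.

\begin{thm}\label{voisin}
Let $f : X \to S$ be the family of smooth sextics in $\PP^5$ whose equations are invariant under $\iota(x_0, \dots, x_5) = (-x_0, -x_1, x_2, \dots, x_5)$. Let $\mathcal{H}_{\R} \to S$ be the bundle of real $\iota$-anti-invariant classes of type $(2,2)$. There is a non-empty open subset of $\mathcal{H}_{\R}$ in which the rational classes are dense and are all motivated.
\end{thm}

Urbanik \cite{Urb} shows that a dense set of rational classes in $\mathcal{H}_\R$ have rational conjugates in each realization separately, with signs that are not determined. Our conclusion is stronger, but we obtain it on an open set which we do not know to be dense. The second application treats isomorphisms of Hodge structures and the generalized Hodge conjecture.

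\begin{cor}\label{isos}
Let $f$, $Z$ and $s$ be as in Theorem \ref{threefolds}.
\begin{itemize}
\item[(i)] Let $X' \to S$ be a second family of Calabi--Yau threefolds. Every isomorphism of Hodge structures $H^3(X_s) \cong H^3(X'_s)$ with finite monodromy orbit on $Z^{\nor}$ is motivated.
\item[(ii)] Let $W \subset H^3(X_s)$ be an $\mono_Z$-stable sub-Hodge structure with $W^{3,0} = 0$. Then $W$ is the image of $H^1(A)$ under a motivated correspondence, for some abelian variety $A$.
\end{itemize}
\end{cor}

Several of the ingredients are due to others. Proposition \ref{key}(i) is a boundary version of the deformation principle of Deligne and Andr\'e; see \cite{Sol} for another extension of that principle. Proposition \ref{key}(ii) is contained in the work of Fujino \cite{Fuj} and of Koll\'ar, Laza, Sacc\`a and Voisin \cite{KLSV}, and Lemma \ref{mmp}(ii) is familiar from the theory of the essential skeleton \cite{NX}. The compatibility of limit motives with products is part of Ayoub's theory of nearby cycles \cite{Ayo}; we give an elementary proof of the case we need. The idea of detecting Hodge classes by the vanishing cycles of nodes appears in the work of Thomas \cite{Tho} and of Green and Griffiths \cite{GG}.

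A recent preprint of Goel \cite{Goe}, cited in \cite{JS}, announces the absolute Hodge conjecture in general. We have not seen that preprint and do not use it. An absolute Hodge class is not known to be motivated, so our results are not formal consequences of that conjecture. We also stress what is not proved here. We construct no new algebraic cycles, and we say nothing about Hodge classes that do not deform.

\subsection{Structure of the Paper}

In \S\ref{motsec} we list the properties of motives that we use, and we attach motives to the global and local invariant cycles of a family. In \S\ref{cysec} we finish the proof of Proposition \ref{key} and prove Theorem \ref{threefolds}. Hypersurfaces are treated in \S\ref{varsec}, which also contains a variant valid in every even dimension. The two applications are given in \S\ref{appsec}.

\section{Motives and Invariant Cycles}\label{motsec}

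\subsection{Properties of Motives}

We work over $\C$ with rational coefficients. The following facts are from \cite[Theorems 0.4--0.6 and \S 7]{And}.

\begin{itemize}
\item[(i)] Andr\'e motives form a semisimple Tannakian category, with an exact faithful tensor functor to Hodge structures. Algebraic correspondences and the inverses of the hard Lefschetz isomorphisms are morphisms. A class is motivated exactly when it lies in the image of a morphism from a Tate motive.
\item[(ii)] In a smooth projective family over a connected base, a global flat section of cohomology which is motivated at one point is motivated at every point.
\item[(iii)] Call a motive \emph{abelian} if it lies in the Tannakian subcategory generated by abelian varieties. Every Hodge class in an abelian motive is motivated. The motives of curves and of K3 surfaces are abelian, and so is $H^1$ of any smooth projective variety.
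\end{itemize}

For singular varieties we use Nori motives \cite[Chapters 9 and 10]{HMS}.

\begin{itemize}
\item[(iv)] Nori motives form a Tannakian category, with an exact faithful tensor functor to mixed Hodge structures. The groups $H^k(Y, Y')$, for $Y'$ a subvariety of $Y$, are objects. Pullbacks, boundary maps and cup products are morphisms. Simple objects are pure, and the sums of pure objects form the category of Andr\'e motives (\cite{Ara}, \cite[Theorem 10.2.7]{HMS}).
\end{itemize}

We say a Nori motive is \emph{of abelian type} if all its simple subquotients are abelian. This property passes to subquotients, extensions and tensor products.

\begin{lem}\label{mv}
Let $Y = \bigcup E_i$ be a projective simple normal crossing variety. Each simple subquotient of $H^k(Y)$ is, for some $p \geq 0$, a summand of $H^{k-p}(B)$, where $B$ is a connected component of an intersection of $p+1$ distinct $E_i$.
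\end{lem}

\begin{proof}
Let $Y' = \bigcup_{i > 1} E_i$. By (iv) the Mayer--Vietoris sequence $H^{k-1}(E_1 \cap Y') \to H^k(Y) \to H^k(E_1) \oplus H^k(Y')$ is a sequence of motives. The claim follows by induction on the number of $E_i$, which we allow to be disconnected.
\end{proof}

\subsection{Global Invariants}\label{globalsec}

Let $Y \to B$ be a smooth projective family over a smooth connected quasi-projective base. We write $\Fix^k(Y) \subset H^k(Y_t)$ for the invariants of $\pi_1(B,t)$. By \cite[4.1.1]{HII}, this is the image of $H^k(\overline{Y})$ for any smooth projective compactification $\overline{Y}$ of $Y$. So it is a submotive of $H^k(Y_t)$, and up to isomorphism it does not depend on $t$. It can only grow when we pull the family back.

\begin{lem}\label{reduction}
Let $v$ be a Hodge class on a power of $X_s$ which is fixed by $\mono_Z$. There is a smooth connected variety $Z'$ with a projective surjection $Z' \to Z^{\nor}$ such that $v$ extends to a global flat section over $Z'$. This section is Hodge at every point, and if it is motivated at one point then $v$ is motivated. Every degeneration along $Z$ lifts to $Z'$ after a finite base change.
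\end{lem}

\begin{proof}
The monodromy orbit of $v$ is finite, so $v$ becomes invariant on a finite \'etale cover of $Z^{\nor}$. Let $Z'$ be a resolution of this cover. The section is everywhere Hodge by the theorem of the fixed part, and the next claim is property (ii). The last claim holds because $Z' \to Z^{\nor}$ is proper and surjective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}(i)]
Let $\overline{\cX}$ be a smooth projective compactification of $\cX$. Suppose $\beta \in H^k(\overline{\cX})$ vanishes on every $E_i$. Then it vanishes on their union $X_0$ by \cite[8.2.7]{HIII}. As $X_0$ is a deformation retract of a neighbourhood, $\beta$ vanishes on the nearby fibres. Hence $\Fix^k$ is a quotient of the image of $H^k(\overline{\cX}) \to \bigoplus_i H^k(E_i)$. We conclude by semisimplicity.
\end{proof}

\subsection{Local Invariants}\label{localsec}

Fix a smooth curve $C$ and a point $0 \in C$. We shrink $C$ around $0$ whenever convenient. A \emph{family} will mean a smooth projective morphism $Y \to C^\circ = C \setminus \{0\}$, and products of families are taken over $C^\circ$. A \emph{model} of $Y$ is an extension to a projective morphism $\cY \to C$ with $\cY$ smooth. For $t$ near $0$ we write
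\[ I^k(Y) \subset H^k(Y_t) \]
for the invariants of the local monodromy around $0$.

\begin{lem}\label{local}
The space $I^k(Y)$ underlies a Nori motive, with the following properties.
\begin{itemize}
\item[(i)] For every model, the specialization map $H^k(Y_0) \to I^k(Y)$ is a surjection of motives.
\item[(ii)] Pullbacks along morphisms of families, and the cup products $I^a(Y) \otimes I^b(Y) \to I^{a+b}(Y)$, are morphisms of motives.
\item[(iii)] The inclusion $\Fix^k(Y) \subset I^k(Y)$ is a morphism of motives.
\end{itemize}
\end{lem}

\begin{proof}
Fix a model $g : \cY \to C$, and let $i$ and $j$ be the inclusions of $0$ and $C^\circ$ in $C$. By the decomposition theorem, $Rg_*\Q$ is the direct sum of the complexes $j_*(R^k g_*\Q|_{C^\circ})[-k]$ and of a complex supported at $0$. The natural map $i^! \to i^*$ is an isomorphism on the last summand. It is zero on the others, because there its source lies in degree $k+2$ and its target in degree $k$. So we have an exact sequence
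\[ H^k(\cY, \cY \setminus Y_0) \to H^k(Y_0) \to I^k(Y) \to 0, \]
and we give $I^k(Y)$ the structure of the cokernel.

Any morphism of families extends to suitable models, by resolving its graph, and specialization commutes with pullback. So pullbacks are morphisms of motives. Applying this to the identity shows that the structure is independent of the model, which gives (i). Cup products are induced by those of $H^*(Y_0)$, which gives (ii). For (iii), let $\overline{\cY}$ be a smooth projective compactification of $\cY$. The morphism $H^k(\overline{\cY}) \to H^k(Y_0) \to I^k(Y)$ has the same kernel as the restriction to $Y_t$, so it factors through $\Fix^k(Y)$.
\end{proof}

\section{Degenerations of Calabi--Yau Varieties}\label{cysec}

\subsection{The Special Fibre}\label{mmpsec}

Let $g : \cX \to C$ be a semistable model of a family of $n$-folds with trivial canonical bundle, with special fibre $X_0 = \sum E_i$. Shrinking $C$, we choose a coordinate $t$ at $0$ and a generator $\omega$ of the line bundle $g_*\omega_{\cX}$. Then
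\[ \mathrm{div}(\omega) = \sum a_i E_i, \qquad \min_i a_i = 0 . \]
We call $E_i$ \emph{essential} if $a_i = 0$. An \emph{essential stratum} is a connected component of an intersection of essential components. Part (i) of the next lemma is Proposition \ref{key}(ii).

\begin{lem}\label{mmp}
\begin{itemize}
\item[(i)] If the degeneration is at infinite distance, then every $E_i$ is uniruled.
\item[(ii)] Every essential stratum has Kodaira dimension at most zero.
\end{itemize}
\end{lem}

\begin{proof}
By \cite[Theorem 1.1]{Fuj}, there is a sequence of flips and divisorial contractions $\cX \dashrightarrow \cY$ over $C$ such that $K_{\cY}$ is trivial over $C$. The divisor $X_0$ is pulled back from $C$, so these are also steps of a $(K_\cX + X_0)$-minimal model program, and $(\cY, Y_0)$ is dlt. The form $\omega$ generates $\omega_{\cY}$. So for every divisor $G$ over $\cX$ the discrepancies satisfy
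\[ a(G; \cY, Y_0) = a(G; \cX, X_0) + \mathrm{ord}_G \Big( \sum a_i E_i \Big). \]

Let $B$ be an essential stratum. Take for $G$ the divisor obtained by blowing up $B$, or $B$ itself if it is a component. Both discrepancies then equal $-1$. A step of the program which is not an isomorphism at the generic point of the centre of $G$ strictly raises the discrepancy \cite[Lemma 3.38]{KM}. Hence $B$ is birational to a log canonical centre $B'$ of $(\cY, Y_0)$. By adjunction \cite[4.16--4.19]{Kol}, $B'$ is normal and $K_{B'} + \Delta \sim_\Q 0$ for some effective $\Delta$. This proves (ii).

For (i), we first show that there are at least two essential components. Suppose there is only one. Near any point of $X_0$ we can write $t = z_0 \cdots z_p$, where the components $z_1 = 0, \dots, z_p = 0$ are not essential. The relative form $\omega / dt$ is then a unit times
\[ z_0^{a_0} z_1^{a_1 - 1} \cdots z_p^{a_p - 1} \, dz_1 \wedge \dots \wedge dz_n , \]
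so its $L^2$ norm on $X_t$ stays bounded as $t \to 0$. This form generates $F^n$ of the canonical extension \cite{Ste}. By Schmid's norm estimates \cite[Theorem 6.6]{Sch}, boundedness means that $N$ kills the limit of $F^n$, contrary to the hypothesis.

So $Y_0$ is reducible. It is also connected, so for each of its components $B'$ the divisor $\Delta$ above is non-zero. Thus $K_{B'}$ has negative degree on a general complete intersection curve, and $B'$ is uniruled by \cite{MM}. The remaining $E_i$ are contracted by the program, and such divisors are uniruled \cite[5-1-8]{KMM}.
\end{proof}

\subsection{The Limit Motive of a Threefold}

\begin{defn}
A family $Y \to C^\circ$ has \emph{abelian limit} if its local monodromy at $0$ is unipotent and every $I^k(Y)$ is of abelian type.
\end{defn}

\begin{prop}\label{cylimit}
A family $Y \to C^\circ$ of Calabi--Yau threefolds which degenerates at infinite distance has abelian limit after a finite base change.
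\end{prop}

\begin{proof}
For $k \neq 3$ the group $H^k(Y_t)$ is spanned by algebraic classes, so its monodromy is finite. After a base change we have $I^k(Y) = \Fix^k(Y) = H^k(Y_t)$, which is a sum of Tate motives by Lemma \ref{local}(iii). We may also assume that there is a semistable model $\cX$ as in \S\ref{mmpsec}. By Lemma \ref{local}(i), it suffices to show that each simple subquotient $M$ of $H^3(X_0)$ is abelian. Let $p$ be as in Lemma \ref{mv}, so that $M$ has weight $3-p$.

If $p \geq 2$, then $M$ comes from a curve or a point. If $p = 0$, then $M$ is a summand of some $H^3(E_i)$. By Lemma \ref{mmp}(i), $E_i$ is dominated by a variety obtained from $\PP^1 \times \Sigma$, with $\Sigma$ a smooth projective surface, by blowing up points and smooth curves. So $H^3(E_i)$ is a summand of a sum of $H^3(\Sigma) \cong H^1(\Sigma)(-1)$, of $H^1(\Sigma)(-1)$, and of twists of $H^1$ of curves. All of these are abelian.

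It remains to treat $p = 1$, where $M$ is a summand of $H^2$ of a surface. If $M$ has type $(1,1)$, it is a Tate motive by the Lefschetz theorem on divisors. So assume that $\Gr_F^0 M \neq 0$. Let $X_e$ be the union of the essential components, and let $X'$ be the union of the others. Since $g_*\omega_{\cX/C}$ commutes with base change \cite{Ste}, the space $H^0(X_0, \omega_{X_0})$ is spanned by the restriction of $\omega/dt$. This section vanishes on $X'$. The exact sequence
\[ 0 \to \omega_{X_e} \to \omega_{X_0} \to \omega_{X_0}|_{X'} \to 0 \]
therefore shows that $H^0(\omega_{X_e}) \to H^0(\omega_{X_0})$ is surjective. By Serre duality, $H^3(X_0, \cO) \to H^3(X_e, \cO)$ is injective. For normal crossing varieties this map is $\Gr_F^0$ of the restriction $H^3(X_0) \to H^3(X_e)$.

It follows that $M$ is not a subquotient of the kernel of the restriction, so it is a subquotient of $H^3(X_e)$. Applying Lemma \ref{mv} to $X_e$, we find that $M$ is a summand of $H^2(B)$ for a two-dimensional essential stratum $B$. This surface has $p_g > 0$, and its Kodaira dimension is at most zero by Lemma \ref{mmp}(ii). So it is birational to a K3 surface or an abelian surface, and $M$ is abelian.
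\end{proof}

\subsection{Products}

A product of two families usually has local invariants which are not sums of products of local invariants. We recover them with the help of a degenerating elliptic curve. Let $\cE \to C^\circ$ be the family $y^2 = x^3 + x^2 + t$, and let $\St = H^1(\cE_t)$. The local monodromy is unipotent, and $\St$ has a basis $e, e'$ with $Ne = 0$ and $Ne' = e$. The special fibre of a model is a curve, so $\cE$ has abelian limit. The motives $I^1(\cE) = \Q e$ and $I^2(\cE)$ have rank one.

\begin{lem}\label{timesE}
If $Y$ has abelian limit, then so does $Y \times \cE$.
\end{lem}

\begin{proof}
Let $J^k \subset I^k(Y \times \cE)$ be the image of $\bigoplus_a I^a(Y) \otimes I^{k-a}(\cE)$. It is of abelian type. An element of $I^k(Y \times \cE)$ has the form
\[ x = x_0 + u \otimes e + w \otimes e' + x_2 \otimes [\mathrm{pt}], \qquad Nx_0 = Nx_2 = Nw = 0, \quad Nu = -w . \]
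It lies in $J^k$ exactly when $w = 0$. We have $x \cup e = x_0 \otimes e \pm w \otimes (e' \cup e)$, which lies in $J^{k+1}$. So cup product is a morphism of motives
\[ I^k(Y \times \cE) \otimes I^1(\cE) \to J^{k+1}, \]
and its kernel is contained in $J^k \otimes I^1(\cE)$. As $I^1(\cE)$ is invertible and abelian, $I^k(Y \times \cE)$ is of abelian type.
\end{proof}

\begin{prop}\label{products}
If $Y$ and $Y'$ have abelian limit, then so does $Y \times Y'$.
\end{prop}

\begin{proof}
By Lemma \ref{timesE}, the families $Y \times \cE^r$ and $Y' \times \cE^r$ have abelian limit for every $r$. So the image of the product map
\[ I^*(Y \times \cE^r) \otimes I^*(Y' \times \cE^r) \to I^*(Y \times Y' \times \cE^r) \]
is of abelian type. Let $M_r \subset I^*(Y \times Y')$ be the submotive of those $x$ for which $x \otimes [\mathrm{pt}]$ lies in this image, where $[\mathrm{pt}]$ spans $I^{2r}(\cE^r) \cong I^2(\cE)^{\otimes r}$. Then $M_r$ is of abelian type. It suffices to show that the $M_r$ span.

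Put $V = H^a(Y_t)$ and $V' = H^b(Y'_t)$. An invariant $x \in V \otimes V'$ is an $N$-equivariant map $V^\vee \to V'$. A nilpotent Jordan block of size $r+1$ is isomorphic to $\Sym^r \St$, which is a direct summand of $\St^{\otimes r}$. So we can write $\mathrm{id}_{V^\vee} = \sum_i p_i s_i$ with $N$-equivariant maps
\[ s_i : V^\vee \to \St^{\otimes r_i}, \qquad p_i : \St^{\otimes r_i} \to V^\vee . \]
The cup product makes $\St$ self-dual. We may therefore regard $s_i$ as an invariant in $V \otimes \St^{\otimes r_i}$, hence as an element of $I^*(Y \times \cE^{r_i})$. In the same way $x p_i$ is an element of $I^*(Y' \times \cE^{r_i})$. The cup product of these two elements is $\pm (x p_i s_i) \otimes [\mathrm{pt}]$. Thus $x p_i s_i \in M_{r_i}$, and $x = \sum_i x p_i s_i$.
\end{proof}

\begin{thm}\label{general}
Let $Y \to C^\circ$ be a product of finitely many families. Suppose that each factor is either an abelian scheme, or a family of Calabi--Yau threefolds which degenerates at infinite distance at $0$. Then every $\Fix^k(Y)$ is an abelian motive. In particular, all invariant Hodge classes are motivated.
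\end{thm}

\begin{proof}
We are free to shrink $C$ and to make finite base changes. Let $A$ be an abelian scheme of relative dimension $m$. We may assume there is a family of curves $\Gamma \to C^\circ$ with semistable reduction, and a morphism $\Gamma \to A$ for which the sum map $\Gamma^m \to A$ is surjective. The family $\Gamma$ has abelian limit by Lemma \ref{local}(i), and so does $\Gamma^m$ by Proposition \ref{products}. Since $H^k(A_t)$ injects into $H^k(\Gamma_t^m)$, the family $A$ has abelian limit.

By Proposition \ref{cylimit} we may now assume that every factor has abelian limit. Then so does $Y$, by Proposition \ref{products}. By Lemma \ref{local}(iii), $\Fix^k(Y)$ is of abelian type. It is semisimple, so it is abelian.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threefolds}]
The first claim follows from Lemma \ref{reduction} and Theorem \ref{general}. If $s$ is Hodge generic in $Z$, then every Hodge class on a power of $X_s$ has finite monodromy orbit, so it is fixed by $\mono_Z$ and is motivated. The Mumford--Tate group is contained in the motivic Galois group. Both are reductive, and we have just seen that they fix the same tensors. So they are equal \cite[Proposition 3.1]{Del82}.
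\end{proof}

\section{Variants of the Main Theorem}\label{varsec}

For hypersurfaces we replace the point at infinite distance by a complete curve. A Lefschetz theorem for the total space shows that an invariant class which is not detected by the singularities is algebraic.

\subsection{A Lefschetz Theorem for Big Divisors}

\begin{lem}\label{biglef}
Let $D$ be a big prime divisor in a smooth projective variety $Y$ of dimension $m$, and let $j \leq m - 2$. Then every class in $H^j(D)$ agrees with the restriction of a class in $H^j(Y)$ on some dense Zariski open subset of $D$.
\end{lem}

\begin{proof}
Write $D \sim_\Q A + cD + B$, with $A$ ample, $c \geq 0$, and $B$ effective and not containing $D$. We have $c < 1$, as otherwise $-A$ would be equivalent to an effective divisor. After rescaling we may assume that $c = 0$.

Let $\pi : \widetilde{Y} \to Y$ be a log resolution of $D + B$ by blow-ups with smooth centres, which is an isomorphism over the generic point of $D$. Choose an effective exceptional $\Q$-divisor $G$ such that $\pi^*A - G$ is ample. Then
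\[ P = \pi^*D - \pi^*B - G \]
is an ample $\Q$-divisor with simple normal crossing support. Let $P_+$ and $P_-$ be the unions of its components with positive and negative coefficient. The divisor $P_+$ contains the strict transform of $D$, and $\pi(P_+) \subset D$. Put $U = \widetilde{Y} \setminus P_-$. We claim that
\begin{equation}\label{vanishing}
H^k(U, U \cap P_+) = 0 \qquad \text{for } k < m .
\end{equation}

Let $\Omega^\bullet$ be the de Rham complex with logarithmic poles along $P_+ + P_-$. The group in \eqref{vanishing}, with complex coefficients, is the hypercohomology of $\Omega^\bullet(-P_+)$. For a divisor $R$ supported on $P_+ + P_-$, the complex $\Omega^\bullet(R)$ depends up to quasi-isomorphism only on which coefficients of $R$ are negative; compare \cite[\S 2]{EV}. Indeed, locally the complex is graded by the monomials in the boundary coordinates, and every piece except that of the monomial $1$ is acyclic. So we may replace $-P_+$ by $-lP$, with $l$ large and divisible. By Serre vanishing and duality, $H^k(\widetilde{Y}, \Omega^p(-lP)) = 0$ for $k < m$ and all $p$. This proves \eqref{vanishing}.

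Thus $H^j(U) \to H^j(U \cap P_+)$ is an isomorphism of mixed Hodge structures. A class $\beta \in H^j(D)$ has weights at most $j$, because $D$ is proper. Its pullback to $U \cap P_+$ therefore comes from $W_j H^j(U)$, which is the image of $H^j(\widetilde{Y})$. Finally, any class on $\widetilde{Y}$ agrees with a class from $Y$ away from the exceptional locus.
\end{proof}

\subsection{Hypersurfaces}

\begin{lem}\label{big}
Let $E$ be a vector bundle of rank six on a smooth projective curve $C$. Let $D \subset \PP(E)$ be a flat family of hypersurfaces of degree $d \geq 3$, whose general member is smooth and varies in moduli. Then $D$ is big.
\end{lem}

\begin{proof}
The divisor $D$ is defined by a section $F$ of $\Sym^d E \otimes L$, where $L$ is a line bundle on $C$ of some degree $a$. Let $E' \subset E$ be the maximal destabilizing subbundle, of slope $\mu$. If $a + d\mu > 0$, then $D$ is big \cite[IV.3.7]{Nak}. Suppose that $a + d\mu \leq 0$.

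All Harder--Narasimhan slopes of $(\Sym^d E / \Sym^d E') \otimes L$ are then negative, so $F$ is a section of $\Sym^d E' \otimes L$. A cone is singular, so $E' = E$. The discriminant of $F$ is now a non-zero section of a line bundle of degree $6(d-1)^5(a + d\mu) \leq 0$. It therefore vanishes nowhere, and $C$ maps to the moduli space of smooth hypersurfaces. That space is affine, so the map is constant, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hypersurfaces}]
Let $v \in H^4(X_s)$ be a Hodge class fixed by $\mono_Z$, and take $Z'$ as in Lemma \ref{reduction}. A general complete intersection curve in $\overline{Z}$ misses $M^{\mathrm{nlc}}$. It is dominated by a smooth projective curve $C$ which has a dense open subset $C^\circ$ mapping to $Z'$. We apply GIT semistable reduction \cite[Lemma 5.3]{Mum} at each point of $C \setminus C^\circ$. After replacing $C$ by a finite cover, this extends the family over $C^\circ$ to a family $D \subset \PP(E)$ of semistable hypersurfaces over $C$. All its members are log canonical, and $D$ is big by Lemma \ref{big}.

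Write $Y = \PP(E)$. By inversion of adjunction \cite{Kaw}, the pair $(Y, D + Y_c)$ is log canonical near each fibre $Y_c$. As $Y_c$ is Cartier and $D$ is smooth over $C^\circ$, the pair $(Y, D)$ is plt. So $D$ is normal with klt singularities \cite[Theorem 5.50]{KM}. Let $\rho : \widetilde{D} \to D$ be a resolution which is an isomorphism over the smooth locus, and for which $G = \rho^{-1}(\mathrm{Sing}\, D)$ is a simple normal crossing divisor with components $G_i$. The fibres of $\rho$ are rationally chain connected \cite[Corollary 1.5]{HM}. Hence each $G_i$ is a uniruled fourfold.

Choose a decomposition of motives
\[ H^4(\widetilde{D}) = K \oplus K', \qquad K = \ker\Big( H^4(\widetilde{D}) \to \bigoplus_i H^4(G_i) \Big). \]
The flat section extending $v$ is the restriction of a Hodge class $\beta + \beta'$, with $\beta \in K$ and $\beta' \in K'$. The motive $K'$ is a summand of $\bigoplus_i H^4(G_i)$, so $\beta'$ is motivated by \cite{CM}.

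The class $\beta$ vanishes on $G$ by \cite[8.2.7]{HIII}. So it lifts to $H^4(\widetilde{D}, G) = H^4(D, \mathrm{Sing}\, D)$, and it is pulled back from $H^4(D)$. We apply Lemma \ref{biglef} with $m = 6$ and restrict to a general fibre $D_t$. We find that $\beta|_{D_t}$, minus a multiple of the square of the hyperplane class, vanishes on a dense open subset of $D_t$. By \cite[8.2.8]{HIII} and the semisimplicity of polarizable Hodge structures, this difference is a sum of Gysin images of Hodge classes of degree two on smooth projective threefolds. So $\beta|_{D_t}$ is algebraic. The flat section is therefore motivated at $t$, and $v$ is motivated.
\end{proof}

When the singularities are nodes, the same argument works in every even dimension. One does not even need to assume that the class is Hodge.

\begin{thm}\label{nodalthm}
Let $Y$ be a smooth projective variety of dimension $2p+1$, with an ample line bundle $L$. Let $C \to |L|$ be a non-constant morphism from a smooth projective curve. Suppose that the general member $D_t$ is smooth and that all members have at worst nodes. Then every class in the vanishing cohomology of $D_t$ with finite monodromy orbit is motivated.
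\end{thm}

\begin{proof}
After a finite base change the class $v$ is invariant, and the total space $D \subset Y \times C$ has only singularities of the form $\sum z_i^2 = t^{2l}$. Blowing up points gives a resolution $\widetilde{D}$ whose exceptional divisors are quadrics and $\PP^1$-bundles over quadrics. Define $K$ and $K'$ in degree $2p$ as above, and write $v$ as the restriction of $\beta + \beta'$. Now $K'$ is a sum of Tate motives, so $\beta'$ is motivated.

The class $\beta$ comes from $H^{2p}(D)$. This group equals $H^{2p}(Y \times C)$, since $D$ is ample. So the projector onto the vanishing cohomology, which is motivated, kills $\beta|_{D_t}$ and sends $\beta'|_{D_t}$ to $v$.
\end{proof}

\section{Applications}\label{appsec}

\subsection{Voisin's Example}

We will show that many Hodge loci in Voisin's family meet the nodal locus, in such a way that the following lemma applies.

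\begin{lem}\label{node}
Let $Y \to C^\circ$ be a family of $2p$-folds. Suppose it extends to a flat projective family over $C$ whose special fibre has a node, with vanishing cycle $\delta \in H_{2p}(Y_t)$. Then pairing with $\delta$ is a morphism of motives $\Fix^{2p}(Y) \to \Q(-p)$.
\end{lem}

\begin{proof}
After a base change, the total space is given near the node by $\sum z_i^2 = t^{2l}$. We blow up the singular point $l$ times. The last exceptional divisor is a smooth quadric $Q$, and in the chart $z = t^l w$ the family is the product of $\{ \sum w_i^2 = 1 \}$ with a disc. Let $\overline{\cY}$ be a smooth projective compactification obtained without changing a neighbourhood of $Q$. In $\overline{\cY}$ the sphere $\delta$ is homologous to a cycle in $Q$, and hence to an algebraic cycle. So $\beta \mapsto \langle \beta|_{Y_t}, \delta \rangle$ is a morphism of motives on $H^{2p}(\overline{\cY})$, and it factors through $\Fix^{2p}(Y)$.
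\end{proof}

Let $R^+$ and $R^-$ be the spaces of $\iota$-invariant and $\iota$-anti-invariant sextic forms. They have dimensions $246$ and $216$. Let $\V_-$ be the anti-invariant part of $R^4 f_*\Q$, which has no $(4,0)$ part. For smooth $F \in R^+$, Griffiths' residues \cite{Gri}
\[ \omega_B = \mathrm{Res} \, \frac{B \, \Omega}{F^2}, \qquad B \in R^-, \]
span the $(3,1)$ part of $\V_-$. The kernel of $B \mapsto \omega_B$ is the $16$-dimensional space $J^-(F)$ spanned by the anti-invariant forms $x_j \, \partial F / \partial x_i$. Thus $h^{3,1}_- = 200$.\footnote{The value printed in \cite[Example 3.4]{Voi} is $208$.} A real class in $\V_-$ has type $(2,2)$ exactly when it is orthogonal to every $\omega_B$.

We take one fact from \cite[Theorem 3.1 and Example 3.4]{Voi}, where it comes from a computation in the Jacobian ring. It is also the input used in \cite{Urb}.

\begin{prop}[Voisin]\label{voisininput}
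There is a dense open subset of $\mathcal{H}_\R$ with the following property. If $\alpha$ is a rational class in this subset, then $\Q\alpha$ is the only non-zero constant subvariation of $\V_-$ along the germ of the Hodge locus of $\alpha$.
\end{prop}

\paragraph{The Dwork sextic.} We work near the invariant sextic
\[ F_0 = \sum_i x_i^6 - 6 \prod_i x_i . \]
Its singular points are nodes, and they form the group $\Gamma = \{ \zeta \in \mu_6^6 : \prod \zeta_i = 1 \} / \mu_6$ of order $1296$. The involution $\iota$ is an element of $\Gamma$. Let $\Pi$ index the $648$ orbits of $\iota$. For $j \in \Pi$ choose a node $p_j$ in the corresponding orbit, with last coordinate $1$. We single out one index and call it $0$. Evaluation at $p_j$ defines linear forms $a_j$ on $R^+$ and $b_j$ on $R^-$.

\begin{lem}\label{matroid}
The common kernel of the $b_j$ is $J^-(F_0)$. There is a subset $I \subset \Pi \setminus \{0\}$ with $200$ elements such that $\{b_j\}_{j \in I}$ and $\{a_j\}_{j \in I \cup \{0\}}$ are both linearly independent.
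\end{lem}

\begin{proof}
Sextic monomials restrict to characters of $\Gamma$. Two of them give the same character exactly when their exponent vectors differ by $k(1, \dots, 1)$ modulo $6$, for some $0 \leq k \leq 5$. If $k = 0$ and the monomials are distinct, both are sixth powers. If $k \neq 0$, the difference has $6-k$ entries equal to $k$ and $k$ entries equal to $k-6$. This forces $k(6-k) \leq 6$, so $k$ is $1$ or $5$, and the two monomials are those appearing in some $x_j \, \partial F_0 / \partial x_i$. So the sextics vanishing on $\Gamma$ are spanned by the $36$ independent forms $x_j \, \partial F_0 / \partial x_i$, of which $20$ are invariant and $16$ are anti-invariant. This proves the first claim. It also shows that the $a_j$ span a space of dimension $226$, and the $b_j$ a space of dimension $200$.

For $T \subset \Pi$, let $r_a(T)$ and $r_b(T)$ be the ranks of the corresponding sets of linear forms, and put $x = |T|/648$. The group $\Gamma$ permutes the lines $\C a_j$ transitively. So the translates of a basis chosen among the $a_j$ meet $T$ in $226x$ elements on average, which gives $r_a(T) \geq 226x$. In the same way $r_b(\Pi \setminus T) \geq 200(1-x)$.

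We apply Edmonds' matroid intersection theorem \cite{Edm} to the forms $b_j$ and to the restrictions of the $a_j$ to $\ker a_0$. It says that the largest size of a common independent set is
\[ \min_{T \subset \Pi} \Big( r_a(T \cup \{0\}) - 1 + r_b(\Pi \setminus T) \Big). \]
For $T = \emptyset$ the quantity in brackets is $200$. Otherwise it is an integer which is at least $199 + 26x > 199$. So the minimum is $200$.
\end{proof}

\paragraph{Periods.} Let $\mathcal{B} \subset R^+$ be a small ball around $F_0$. Fix a complement $L$ of $J^-(F_0)$ in $R^-$. It is also a complement of $J^-(F)$ for $F \in \mathcal{B}$. In the chart $x_5 = 1$, each $F \in \mathcal{B}$ has a unique critical point near $p_j$. Its critical value $u_j(F)$ is holomorphic in $F$, and $du_j = a_j$ at $F_0$. The sextic $F$ is singular exactly when some $u_j(F)$ vanishes.

Let $V$ be a fibre of $\V_-$ over $\mathcal{B}$, with real coefficients. Let $\delta_j \in V$ be the difference of the vanishing cycle at $p_j$ and its image under $\iota$. The $\delta_j$ are mutually orthogonal, and $(\delta_j, \delta_j) = 4$. Let $\Theta$ be their span, so that $V = \Theta \oplus \Theta^\perp$.

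A class $\mu \in \Theta^\perp$ is represented by a cycle which avoids small balls around the nodes. So $(\mu, \omega_B)$ is a holomorphic function on $\mathcal{B}$. For the vanishing cycles, the Morse lemma with parameters shows that the period of a form with a simple pole is $u_j^{3/2}$ times a holomorphic function \cite[Lemma 12.2]{AGV}. Differentiating in the critical value gives
\begin{equation}\label{periods}
(\delta_j, \omega_B) = \sqrt{u_j(F)} \; h_j(F, B), \qquad h_j(F_0, B) = c_j \, b_j(B), \qquad c_j \neq 0,
\end{equation}
where $h_j$ is holomorphic in $F \in \mathcal{B}$ and linear in $B$. For $\lambda \in V$ we write $\Psi(F, \lambda) \in L^\vee$ for the linear form $B \mapsto (\lambda, \omega_B)$.

\begin{lem}\label{surj}
The $\R$-linear map $\Theta^\perp \to L^\vee$ given by $\mu \mapsto \Psi(F_0, \mu)$ is surjective.
\end{lem}

\begin{proof}
If it is not, there is a non-zero $B \in L$ such that $\mathrm{Re}\,(\mu, \omega_B)$ vanishes at $F_0$ for all $\mu \in \Theta^\perp$. By Lemma \ref{matroid} we have $b_j(B) \neq 0$ for some $j$. Choose $A \in R^+$ vanishing at no node, and consider the smooth sextics $F_0 + \varepsilon A$. Write $\mathrm{Re}\, \omega_B = \eta' + \eta''$ with $\eta' \in \Theta^\perp$ and $\eta'' \in \Theta$. Then $\eta' = O(|\varepsilon|)$. If $\varepsilon$ tends to zero along a general ray, then \eqref{periods} gives $(\eta'', \eta'') \geq c |\varepsilon|$ for some $c > 0$. So $\mathrm{Re}\, \omega_B$ has positive square for small $\varepsilon$. This contradicts the Hodge--Riemann relations, since $\omega_B$ is primitive of type $(3,1)$.
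\end{proof}

\begin{proof}[Proof of Theorem \ref{voisin}]
Take $I$ as in Lemma \ref{matroid}. The functions $u_j$ with $j \in I \cup \{0\}$ are part of a coordinate system on $\mathcal{B}$. Let $\mathcal{B}' \to \mathcal{B}$ be the smooth cover on which $u_j = \tau_j^2$ for these $j$. Let $o \in \mathcal{B}'$ be the point above $F_0$, and let $\Delta$ be the divisor $\tau_0 = 0$. Put
\[ \lambda_0 = \sum_{j \in I \cup \{0\}} \delta_j . \]
By \eqref{periods}, the map $\Psi(\cdot, \lambda)$ is holomorphic on $\mathcal{B}'$ for every $\lambda \in \lambda_0 + \Theta^\perp$, and $\Psi(o, \lambda_0) = 0$. The derivatives of $\Psi(\cdot, \lambda_0)$ at $o$ in the directions $\tau_j$, $j \in I$, are the forms $c_j b_j$. These are a basis of $L^\vee$. So the restriction of $\Psi(\cdot, \lambda_0)$ to $\Delta$ is a submersion at $o$.

Invariant sextics separate the orbits of $\iota$, so no $u_k$ with $k \neq 0$ vanishes identically on $\Delta$. Choose $y \in \Delta$ close to $o$ with $u_k(y) \neq 0$ for all $k \neq 0$. By Lemma \ref{surj} there is $\lambda_1 \in \lambda_0 + \Theta^\perp$, close to $\lambda_0$, with $\Psi(y, \lambda_1) = 0$. The restriction of $\Psi(\cdot, \lambda_1)$ to $\Delta$ is still a submersion at $y$, and $(\lambda_1, \delta_0) = 4$.

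On a small ball around $y$, the fibres off $\Delta$ are smooth and the local system $\V_-$ is trivial. The map $\Psi(\cdot, \lambda)$ is holomorphic there for \emph{every} $\lambda \in V$. We now apply the implicit function theorem. For all $\lambda$ in a neighbourhood $U \subset V$ of $\lambda_1$, the zero set of $\Psi(\cdot, \lambda)$ near $y$ is a connected complex manifold $Z_\lambda$ which meets $\Delta$ transversally. We may assume that $(\lambda, \delta_0) \neq 0$ on $U$. The pairs $(z, \lambda)$ with $\lambda \in U$ and $z \in Z_\lambda \setminus \Delta$ form a real manifold. It maps submersively to $U$, and by a local homeomorphism to $\mathcal{H}_\R$. Its image in $\mathcal{H}_\R$ is therefore a non-empty open set in which the rational classes are dense. Let $\mathcal{U}$ be the intersection of this image with the dense open set of Proposition \ref{voisininput}.

Let $\alpha$ be a rational class in $\mathcal{U}$. By \cite{CDK}, the connected manifold $Z_\alpha \setminus \Delta$ maps openly to an irreducible algebraic component of the locus of Hodge classes, which is finite over $S$. Let $Z^+$ be the normalization of $R^+$ in the function field of this component. By Riemann's extension theorem we get a holomorphic map $Z_\alpha \to Z^+$. It has finite fibres and its target is normal of the same dimension, so it is open. Choose an algebraic curve in $Z^+$ through the image of a point of $Z_\alpha \cap \Delta$, not contained in the discriminant. Along this curve $\alpha$ is invariant, and the sextic acquires a node whose vanishing cycle pairs non-trivially with $\alpha$.

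Let $Z'$ be a resolution of the part of $Z^+$ lying over $S$. After a finite base change our curve lifts to $Z'$ away from the discriminant. The anti-invariant part of $\Fix^4(X \times_S Z')$ is a motive, and by Proposition \ref{voisininput} it is the line $\Q\alpha$. Lemma \ref{node} gives a non-zero morphism from this motive to $\Q(-2)$, which must be an isomorphism. So $\alpha$ is motivated.
\end{proof}

\begin{rem}
The Hodge locus of an anti-invariant class is cut out by $200$ equations in a moduli space of dimension $226$, so it always has positive dimension. By Theorems \ref{fourfolds} and \ref{hypersurfaces}, such a class can fail to be motivated only if every component of its Hodge locus is bounded and has a boundary divisor in $M^{\mathrm{nlc}}$. We have not been able to exclude this case.
\end{rem}

\subsection{Motivated Isomorphisms}

\begin{proof}[Proof of Corollary \ref{isos}]
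For (i), we apply Lemma \ref{reduction} to the family $X \times_S X'$. Over $Z'$ the given isomorphism extends to an isomorphism of variations of Hodge structure. Being at infinite distance depends only on the variation, so a degeneration at infinite distance for $X$ is also one for $X'$. The claim follows from Theorem \ref{general}.

For (ii), the orthogonal projector onto $W$ is a Hodge class fixed by $\mono_Z$. So over a suitable $Z'$ the space $W$ extends to a subvariation, whose types are $(2,1)$ and $(1,2)$. By \cite[4.4.3]{HII}, this subvariation is a Tate twist of the first cohomology of an abelian scheme $A \to Z'$. Its inclusion in $R^3 f_*\Q$ is an invariant Hodge class on the product of $A$ with the pullback of $X$. This class is motivated over a degenerating curve by Theorem \ref{general}, and hence over all of $Z'$.
\end{proof}

\end{document}
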